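# Sharp error bounds for the maximum entropy Gaussian approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a polytope cut from ${\mathbb R}^n_+$ by $d$ linear equations. We prove that the ratio of $\operatorname{vol}P$ to the Barvinok–Hartigan Gaussian formula always lies between $e^{-\sigma/10}$ and $e^{2\sigma}$, where $\sigma$ is the sum of the squared leverage scores at the analytic center. In terms of $d$ and the largest score we obtain the optimal constants. Consequently, the condition $\lambda\gtrsim\theta^2\epsilon^{-2}(d+\ln(1/\epsilon))^2\ln(n/\epsilon)$ of Barvinok and Hartigan can be replaced by $\lambda\ge\theta^2d/\epsilon$, which is best possible up to a constant factor. The same condition, up to a constant, suffices for integer and 0-1 points. We also find the optimal bases in the Barvinok–Rudelson volume estimate, and the minimal central sections of the regular simplex in every dimension and codimension.

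## 1. Introduction

This paper is about the accuracy of the formulas of Barvinok and Hartigan [BH10] for the volume of a polytope and for the number of its integer points. Each formula requires solving one entropy maximization problem and evaluating determinants.

Two kinds of general guarantees are known for the volume. If the defining equations satisfy a strong roundness condition, the relative error is small [BH10]. With no condition, the formula is correct within a factor exponential in the number of equations [BR21]. We prove estimates that hold for all polytopes and imply sharp forms of both statements.

**(1.1) Definitions and notation.** Throughout,
$$P=\{x\in{\mathbb R}^n:\ Ax=b,\ x\ge0\},$$
where $A$ is a $d\times n$ matrix of rank $d<n$ with columns $a_1,\dots,a_n$. We assume that $P$ is bounded and contains a *positive* point, meaning one with all coordinates positive. Thus every $a_j$ is non-zero and $k=\dim P=n-d$. Volumes and integrals over affine subspaces refer to the induced Euclidean measure.

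We write $x=(\xi_1,\dots,\xi_n)$, $z=(\zeta_1,\dots,\zeta_n)$ and $\mathbf 1=(1,\dots,1)$. The matrix $uu^T$ is denoted by $u\otimes u$. We need three functions connected with Stirling's formula:
$$\mu(y)=\ln\frac{\Gamma(y)}{\sqrt{2\pi}\,y^{y-1/2}e^{-y}},\qquad \phi(s)=s\,\mu(1/s),\qquad \chi(y)=\ln\frac{\sqrt y\,\Gamma(y-1/2)}{\Gamma(y)}.$$
We set $\phi(0)=0$. As $y\to\infty$, we have $\mu(y)\sim1/(12y)$ and $\chi(y)\sim3/(8y)$. Results of [BH10] are cited by their numbers in the arXiv version.

**(1.2) The approach.** In [BH10] the volume is written as a Fourier integral. Taking absolute values gives good upper bounds. Lower bounds are harder, because the integrand oscillates.

We use an identity with a positive integrand instead. Sample independent exponential random variables and move the resulting point to the nearest point of $P$ in the sense of relative entropy. This defines a probability density on $P$, and an upper bound for that density is a lower bound for $\operatorname{vol}P$. The density is an integral over ${\mathbb R}^d$, which we estimate by the Brascamp–Lieb inequality. We then bound the logarithm of the estimate by an affine function, and cancel its linear part by choosing the means of the random variables.

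## 2. Main results

**(2.1) Gaussian approximation for volume.** For a positive point $z\in P$, let $B$ be the matrix with columns $\zeta_ja_j$, and let
$${\mathcal E}(z)=\frac{e^n\zeta_1\cdots\zeta_n}{(2\pi)^{d/2}}\left(\frac{\det AA^T}{\det BB^T}\right)^{1/2},\qquad R(z)=\frac{\operatorname{vol}P}{{\mathcal E}(z)}.$$
The Gaussian formula of [BH10] is the value of $\mathcal E$ at the *analytic center*, the point of $P$ maximizing $\sum_j\ln\xi_j$.

Let $(p_{ij})=B^T(BB^T)^{-1}B$ be the orthogonal projection onto the row space of $B$. Its diagonal entries $\ell_j=p_{jj}$ are the *leverage scores*. They satisfy $0<\ell_j\le1$ and $\sum_j\ell_j=d$.

**(2.2) Theorem.** *Let $z$ be the analytic center of $P$, let $R=R(z)$ and let $\sigma=\sum_{j=1}^n\ell_j^2$.*

1. *We have*
$$e^{-\sigma/10}\ \le\ R\ \le\ e^{2\sigma}.$$
2. *Suppose that $\ell_j\le\delta\le1$ for all $j$. Then*
$$R\ \ge\ e^{-d\mu(1/\delta)}\ \ge\ e^{-d\delta/12}.$$
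*If, moreover, $\delta<2/3$, then*
$$R\ \le\ e^{d\chi(1/(2\delta))}\ \le\ \left(1-\tfrac32\delta\right)^{-d/2}.$$
3. *We have*
$$\left(\sqrt{2\pi}/e\right)^d\ \le\ R\ \le\ \left(\sqrt{2\pi}\right)^d.$$

**(2.3) Corollary.** *Let $z$ be the analytic center. Suppose that*
$$\frac12\sum_{j=1}^n\zeta_j^2\langle a_j,t\rangle^2\ge\lambda\|t\|^2\quad\text{for all }t\in{\mathbb R}^d,\qquad \zeta_j\|a_j\|\le\theta\quad\text{for all }j.$$
*If $0<\epsilon\le1/2$ and*
$$\lambda\ \ge\ \theta^2d/\epsilon,$$
*then $|R-1|\le\epsilon$.*

Theorem 2.2 of [BH10] reaches this conclusion when $\lambda\ge\gamma\theta^2\epsilon^{-2}(d+\ln(1/\epsilon))^2\ln(n/\epsilon)$ for an absolute constant $\gamma$.

Barvinok and Rudelson [BR21] proved that $e^{-d/2-o(d)}\le R\le(1.19\sqrt{2\pi})^d$. This determines the volume within a factor of about $4.89^d$, and Part (3) reduces the factor to $e^d$.

For densities of general sums of independent vectors, Katsevich [Ka25] obtained a relative error of order $d^2/n$ under analytic hypotheses on the summands. This is the order of $\sigma$ when the scores are comparable. Theorem 2.2 needs no such hypotheses, and it does not require $\sigma$ to be small.

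The examples of Section 4 show the following.

- The condition of Corollary 2.3 is optimal up to a constant factor.
- The first lower bound in Part (2) is attained for every $d$ whenever $1/\delta\ge2$ is an integer.
- The first upper bound in Part (2), with $d-1$ in place of $d$, is approached whenever $1/(2\delta)$ is an integer.
- Neither base in Part (3) can be improved.

We do not determine the best constants in Part (1). They lie in $[1/12,\,1/10]$ and $[\ln\pi,\,2]$ respectively.

Theorem 2.2 and Corollary 2.3 are proved in Section 7.

**(2.4) Lower bounds at an arbitrary point.** All our lower bounds for volume come from the next inequality, in which $z$ need not be the analytic center.

**(2.5) Theorem.** *For every positive point $z\in P$ we have $R(z)\ge e^{-D}$, where*
$$D=\sum_{j=1}^n\phi(\ell_j)+\frac1{30}\sum_{i,j=1}^np_{ij}^2(\ell_i-\ell_j)^2. \tag{2.5.1}$$

Equality holds for all the products of simplices in Section 4.1. We do not know whether the second sum can be omitted. Theorem 2.5 is proved in Section 6.

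Optimizing over $z$ gives the exact lower bound for given $n$ and $d$.

**(2.6) Theorem.** *For every positive point $z\in P$ we have*
$$\operatorname{vol}P\ \ge\ \frac{(k+1)^{k+1/2}}{k!}\,\zeta_1\cdots\zeta_n\left(\frac{\det AA^T}{\det BB^T}\right)^{1/2}. \tag{2.6.1}$$
*In particular, for $1\le k\le n-1$, every $k$-dimensional section of the regular simplex $\{x\in{\mathbb R}^n_+:\ \sum_j\xi_j=1\}$ through its centroid has volume at least*
$$\frac{\sqrt{k+1}}{k!}\left(\frac{k+1}{n}\right)^k.$$
*This value is attained if and only if the section is parallel to a $k$-dimensional face.*

For hyperplane sections, $k=n-2$, the last statement was a long-standing conjecture. Brzezinski [Br13] proved it up to a constant factor and Tang [Ta24] up to a factor of $1-o(1)$. Ambrus and Gárgyán [AG26] recently settled it by classifying critical sections. Our proof, given in Section 7, is independent of theirs and covers all $k$.

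**(2.7) Gaussian approximation for the number of integer and 0-1 points.** Now let $A$ and $b$ be integer. We treat two problems together.

In the *integer case*, ${\mathcal N}=|P\cap{\mathbb Z}^n|$, and $z$ maximizes $\sum_j\bigl((\xi_j+1)\ln(\xi_j+1)-\xi_j\ln\xi_j\bigr)$ on $P$. We put $v_j=\zeta_j+\zeta_j^2$ and $\omega_j=1+\zeta_j$.

In the *binary case*, ${\mathcal N}=|P\cap\{0,1\}^n|$, and we assume that $P$ meets $(0,1)^n$. The point $z$ maximizes $-\sum_j\bigl(\xi_j\ln\xi_j+(1-\xi_j)\ln(1-\xi_j)\bigr)$ on $P\cap[0,1]^n$. We put $v_j=\zeta_j-\zeta_j^2$ and $\omega_j=1$.

In both cases, $S$ denotes the maximum value, $B$ is the matrix with columns $\sqrt{v_j}\,a_j$, and $\ell_j$ are the leverage scores of this $B$.

**(2.8) Theorem.** *Suppose that for some $\lambda>0$ and $\theta\ge1$*
$$q(t)=\frac12\sum_{j=1}^nv_j\langle a_j,t\rangle^2\ge\lambda\|t\|^2\quad\text{for all }t\in{\mathbb R}^d,\qquad \omega_j\|a_j\|_1\le\theta\quad\text{for all }j.$$
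*Let $\tilde\sigma=\sum_j\omega_j^2\ell_j^2/v_j$. Then $\tilde\sigma\le\theta^2d/(2\lambda)$. If $\tilde\sigma\le1/9$, then*
$${\mathcal N}=e^S\left(\frac{\kappa}{(2\pi)^{d/2}(\det BB^T)^{1/2}}+\Delta\right),$$
*where $\kappa$ and $\Delta$ have the following properties.*

1. *We have $|\kappa-1|\le9\tilde\sigma+d\,e^{-\lambda/(16\theta^2)}$. In particular, $|\kappa-1|\le\epsilon$ if $0<\epsilon\le1/2$ and $\lambda\ge16\,\theta^2d/\epsilon$.*
2. *Suppose that $v_j\ge\alpha$ for all $j$, where $0<\alpha\le1/4$. Suppose also that for each standard basis vector $e_i$ of ${\mathbb Z}^d$ there is a non-empty finite set $Y_i\subset{\mathbb Z}^n$ of solutions of $Ay=e_i$ with*
$$\frac1{|Y_i|}\sum_{y\in Y_i}\langle y,x\rangle^2\le\rho\|x\|^2\quad\text{for all }x\in{\mathbb R}^n.$$
*Then $|\Delta|\le\exp\{-\alpha/(160\,\theta^2\rho)\}$.*

Any $\theta$ admissible in Theorem 2.4 or 2.6 of [BH10] is admissible here. Thus the condition on $\lambda$ improves just as it does for volumes, and it is again optimal up to a constant (Section 5.1). The arithmetic term $\Delta$ is the same integral as in [BH10], and we claim no improvement for it. Unlike Theorem 2.2, this result requires the error parameter to be small.

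Theorem 2.8 is proved in Section 8.

## 3. Entropy projection

**(3.1) Rescaling.** Fix a positive $z\in P$, let $B$ be as in Section 2.1, and let $U=(BB^T)^{-1/2}B$. The columns $u_j$ of $U$ are non-zero and satisfy
$$\sum_{j=1}^nu_j\otimes u_j=I,\qquad\langle u_i,u_j\rangle=p_{ij},\qquad\sum_{i=1}^np_{ij}^2=\ell_j. \tag{3.1.1}$$
The matrix $Z=\operatorname{diag}(\zeta_1,\dots,\zeta_n)$ maps the polytope
$$K=\{x\ge0:\ Ux=U\mathbf 1\}$$
onto $P$. Let $T$ be the factor by which it multiplies $k$-dimensional volume, and let the columns of $V$ be an orthonormal basis of $\ker B$. We compute $|\det[ZV,\ ZB^T]|$ directly, and also by splitting ${\mathbb R}^n$ into $\ker A$ and its orthogonal complement. This gives
$$\det Z\,(\det BB^T)^{1/2}=T\,\frac{\det BB^T}{(\det AA^T)^{1/2}}.$$
Therefore
$${\mathcal E}(z)=(2\pi)^{-d/2}e^n\,T\qquad\text{and}\qquad R(z)=(2\pi)^{d/2}e^{-n}\operatorname{vol}K. \tag{3.1.2}$$

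For positive $x\in K$ and for $r=(r_1,\dots,r_n)\in{\mathbb R}^n$, we define
$$H(x)=\sum_{j=1}^n\xi_j\,u_j\otimes u_j,\qquad J_r(x)=\int_{{\mathbb R}^d}\exp\Bigl\{\sum_{j=1}^n\xi_j\bigl(\langle u_j,t\rangle+r_j-e^{\langle u_j,t\rangle+r_j}\bigr)\Bigr\}\,dt.$$

**(3.2) Theorem.** *For every $r\in{\mathbb R}^n$,*
$$\int_Ke^{-\langle r,\,x-\mathbf 1\rangle}\det H(x)\,J_r(x)\,dx=1.$$

*Proof.* Write $s_j=\langle u_j,t\rangle$. To a positive $x\in K$ and $t\in{\mathbb R}^d$ we assign the point $w\in{\mathbb R}^n$ with coordinates
$$w_j=\ln\xi_j+s_j+r_j.$$
This map is a bijection onto ${\mathbb R}^n$, a fact familiar from log-linear models [Bi63]. Indeed, given $w$, the function $t\mapsto\sum_j(e^{w_j-r_j-s_j}+s_j)$ is strictly convex and tends to $+\infty$ at infinity. It therefore has exactly one critical point. Its gradient vanishes precisely when the point with coordinates $\xi_j=e^{w_j-r_j-s_j}$ lies in $K$.

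With $X=\operatorname{diag}(\xi_1,\dots,\xi_n)$, the differential of the map is $X^{-1}[V,\ XU^T]$. The matrix with row blocks $V^T$ and $U$ is orthogonal, and
$$\begin{pmatrix}V^T\\U\end{pmatrix}[V,\ XU^T]=\begin{pmatrix}I&V^TXU^T\\0&H(x)\end{pmatrix}.$$
Hence the absolute value of the Jacobian is $\det H(x)/(\xi_1\cdots\xi_n)$, and
$$1=\int_{{\mathbb R}^n}\prod_je^{w_j-e^{w_j}}\,dw=\int_K\det H(x)\int_{{\mathbb R}^d}\exp\Bigl\{\sum_j\bigl(s_j+r_j-\xi_je^{s_j+r_j}\bigr)\Bigr\}\,dt\,dx.$$
Since $Ux=U\mathbf 1$, we have $\sum_js_j=\sum_j\xi_js_j$. Also $\sum_jr_j=\sum_j\xi_jr_j-\langle r,x-\mathbf 1\rangle$. Substituting these two identities completes the proof. ∎

The integrand of Theorem 3.2 is the density described in Section 1.2, for exponential variables with means $e^{-r_j}$.

## 4. Extremal examples and transportation polytopes

**(4.1) Products of simplices.** Split the coordinates into $d$ groups of sizes $n_1,\dots,n_d$, and require the $i$-th group to sum to $n_i$. The analytic center is $\mathbf 1$. The projection $(p_{ij})$ is block diagonal, with all entries of the $i$-th block equal to $1/n_i$. Since $\operatorname{vol}P=\prod_in_i^{n_i-1/2}/\Gamma(n_i)$, we get
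$$R=\exp\Bigl\{-\sum_{i=1}^d\mu(n_i)\Bigr\}=e^{-D}.$$

If all $n_i$ equal $m\ge2$, then $R=e^{-d\mu(m)}$, $\delta=1/m$ and $\sigma=d/m$. Here $\theta=1$ and $\lambda=m/2$. Lemma 6.3 gives $\mu(m)\ge1/(15m)$, so
$$R\le\exp\{-\theta^2d/(30\lambda)\}.$$
Hence relative error $\epsilon$ requires $\lambda$ of order at least $\theta^2d/\epsilon$.

The choice $n_1=2$ and $n_2=\dots=n_d=1$ shows that the base $e^{-\mu(1)}=\sqrt{2\pi}/e$ in Part (3) is optimal.

**(4.2) Sections of cones.** Let $U_0$ be a $(d-1)\times n$ matrix with orthonormal rows and $U_0\mathbf 1=0$. Let $P$ be the section of the cone ${\mathcal C}=\{x\ge0:\ U_0x=0\}$ by the hyperplane $\sum_j\xi_j=n$. Its analytic center is $\mathbf 1$, and its scores exceed those of $U_0$ by $1/n$. By homogeneity,
$${\mathcal I}=\int_{\mathcal C}e^{-\xi_1-\dots-\xi_n}\,dx=k!\,n^{-k-1/2}\operatorname{vol}P.$$
Appending zero columns to $U_0$ leaves $\mathcal I$ unchanged. If we let $n\to\infty$ in this way, Stirling's formula gives $R\to(2\pi)^{(d-1)/2}{\mathcal I}$.

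For the equations $\xi_1=\dots=\xi_d$ we have ${\mathcal I}=d^{-1/2}$. So the base $\sqrt{2\pi}$ in Part (3) is optimal.

Next, take $d-1$ equations in disjoint sets of variables, each of the form $\xi_1+\dots+\xi_m=\xi_{m+1}+\dots+\xi_{2m}$. By Fourier inversion, each equation contributes to $\mathcal I$ the factor
$$\frac1{2\pi}\int_{\mathbb R}\Bigl(1+\frac{s^2}{2m}\Bigr)^{-m}ds=\frac{e^{\chi(m)}}{\sqrt{2\pi}}.$$
Thus $R\to e^{(d-1)\chi(m)}$, while $\max_j\ell_j\to1/(2m)$ and $\sigma\to(d-1)/(2m)$. For $m=1$ and $d\geq 2$ we obtain $(\ln R)/\sigma\to\ln\pi$.

**(4.3) Multi-index transportation polytopes.** Let $P$ consist of the non-negative $k_1\times\dots\times k_\nu$ arrays with given positive sums over the coordinate hyperplanes. Here $n=k_1\cdots k_\nu$ and $d=k_1+\dots+k_\nu-\nu+1$.

The row space of $A$ is invariant under a transitive group of coordinate permutations, so every leverage score of $A$ equals $d/n$. Suppose that the coordinates of the analytic center are within a factor $M$ of each other. Comparing $BB^T$ with $AA^T$ gives $\ell_j\le M^2d/n$, and hence
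$$|\ln R|\le2M^2d^2/n.$$

If $M$ and $\nu$ are fixed and all $k_i$ are of order $N$, the right side is $O(N^{2-\nu})$. So the Gaussian formula is asymptotically exact for every $\nu\ge3$. This was proved for $\nu\ge5$ and conjectured for $\nu\ge3$ in [BH10]. The volume problem for $\nu=3$ is listed as open in [Be14]. For $\nu=2$ the bound is $O(1)$, and a constant correction does occur [CM07], [BH12].

**(4.4) Planar transportation polytopes.** Let $P_N$ consist of the non-negative $N\times N\times N$ arrays with all line sums equal to 1. By symmetry $\zeta_j=1/N$ and $\ell_j=d/n$, where $n=N^3$ and $d=3N^2-3N+1$. Thus $\sigma\le9N$, and
$$\ln\operatorname{vol}P_N=N^3-(N-1)^3\ln N-\tfrac32N^2\ln(2\pi)+O(N).$$
The estimate in [BR21] has error $O(N^2)$.

## 5. Examples for integer points and multi-way contingency tables

**(5.1) Optimality of Theorem 2.8.** Take $d$ equations in disjoint sets of variables. In the integer case let each be of the form $\xi_1+\dots+\xi_m=m$, and in the binary case of the form $\xi_1+\dots+\xi_{2m}=m$. In both cases we may take $\theta^2/\lambda=4/m$. The ratio of $\mathcal N$ to the Gaussian term is
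$$\left(\binom{2m}{m}\frac{\sqrt{\pi m}}{4^m}\right)^d=\exp\Bigl\{-\bigl(1+o(1)\bigr)\frac{\theta^2d}{32\lambda}\Bigr\}\quad\text{as }m\to\infty.$$
The same asymptotic formula holds for $\kappa$. Indeed, the integral (8.2.1) splits into $d$ factors, and restricting it to the cube that defines $\kappa$ changes each factor by a relative amount exponentially small in $m$.

**(5.2) Multi-way contingency tables.** Consider the integer or 0-1 points of the polytope of Section 4.3, with integer margins, fixed $\nu\ge3$, and all $k_i$ of order $N$. Assume that the $v_j$ lie between two positive constants.

Sections 4.2 and 5.2 of [BH10] provide a system of equations with $\theta=O(1)$, $\lambda=\Omega(N^{\nu-2})$, $\rho=O(N^{1-\nu})$ and $\det BB^T=N^{O(N)}$. Hence $\Delta$ is exponentially small relative to the Gaussian term. As in Section 4.3, we have $\tilde\sigma=O(d^2/n)$.

The Gaussian formulas therefore have relative error $O(N^{2-\nu})$. Benson-Putnins [Be14] obtained $O(N^{5/2-\nu})$ under these assumptions.

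## 6. Proof of Theorem 2.5

We use Ball's form [Ba89] of the Brascamp–Lieb inequality [BL76a].

**(6.1) Lemma.** *Let $w_1,\dots,w_n\in{\mathbb R}^m$ be non-zero vectors with $\sum_jw_j\otimes w_j=I$. Let $c_j=\|w_j\|^2$, so that $\sum_jc_j=m$. Then for measurable $f_j:{\mathbb R}\to{\mathbb R}_+$,*
$$\int_{{\mathbb R}^m}\prod_jf_j(\langle w_j,t\rangle)\,dt\ \le\ \prod_j\left(\frac1{\sqrt{c_j}}\int_{\mathbb R}f_j^{1/c_j}\right)^{c_j}.$$

**(6.2) Lemma.** *For positive $x\in K$, let $H=H(x)$, let $q_j=\langle H^{-1}u_j,u_j\rangle$, and let*
$$\Phi(x)=\frac12\ln\det H+\sum_{j=1}^n\xi_j\phi(q_j).$$
*Then for every $r\in{\mathbb R}^n$,*
$$\det H\cdot J_r(x)\ \le\ (2\pi)^{d/2}\exp\Bigl\{\Phi(x)-\sum_{j=1}^n\xi_j\Bigr\}.$$

*Proof.* Replace $t$ by $H^{-1/2}t$ in the integral $J_r(x)$. This produces the factor $(\det H)^{-1/2}$. Apply Lemma 6.1 with
$$w_j=\sqrt{\xi_j}\,H^{-1/2}u_j,\qquad c_j=\xi_jq_j,\qquad f_j\bigl(\sqrt{\xi_j}\,s\bigr)=\exp\bigl\{\xi_j(s+r_j-e^{s+r_j})\bigr\}.$$
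With $y=1/q_j$ we have
$$\frac1{\sqrt{c_j}}\int_{\mathbb R}f_j^{1/c_j}=\sqrt y\int_{\mathbb R}e^{y(s-e^s)}\,ds=\frac{\sqrt y\,\Gamma(y)}{y^y}=\sqrt{2\pi}\,e^{-y+\mu(y)}.$$
It remains to note that $c_jy=\xi_j$, that $c_j\mu(y)=\xi_j\phi(q_j)$, and that $\sum_jc_j=d$. ∎

The bound does not depend on $r$. We now look for an affine majorant of $\Phi$, beginning with two lemmas on functions of one variable.

**(6.3) Lemma.** *The function $\phi$ is convex on $[0,\infty)$, satisfies $\phi(0)=\phi'(0)=0$, and*
$$\frac2{15}\le\phi''(s)\le\frac16\quad\text{for }0<s\le1.$$
*Moreover,*
$$y^2\mu''(y)\le\frac12-\frac y{1+2y}\quad\text{for }y>0. \tag{6.3.1}$$

*Proof.* The classical formulas for $(\ln\Gamma)''$ give
$$\mu''(y)=\sum_{i=0}^\infty\frac1{(y+i)^2}-\frac1y-\frac1{2y^2}=\int_0^\infty\Bigl(\frac t2\coth\frac t2-1\Bigr)e^{-yt}\,dt.$$
The function
$$\frac t2\coth\frac t2-1=\sum_{i=1}^\infty\frac{2t^2}{t^2+4\pi^2i^2}$$
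is positive and lies between $t^2/12-t^4/720$ and $t^2/12$. Hence $y^3\mu''(y)$ is positive and lies between $1/6-1/(30y^2)$ and $1/6$.

For $y=1/s$ we have $\phi'(s)=\mu(y)-y\mu'(y)$ and $\phi''(s)=y^3\mu''(y)$. Together with $\mu(y)=O(1/y)$ and $\mu'(y)=O(1/y^2)$ as $y\to\infty$, this proves the statements about $\phi$.

By convexity,
$$\sum_{i\ge1}(y+i)^{-2}\le\int_{1/2}^\infty(y+t)^{-2}\,dt=\frac1{y+1/2}.$$
Inserting this in the series for $\mu''$ gives (6.3.1). ∎

**(6.4) Lemma.** *For $h>0$ let*
$$G(h)=h\ln\frac{3h}{1+2h}-\frac12\ln\frac{1+2h}3.$$

1. *If $0<\ell\le1$, then*
$$\tfrac12\ln h+\mu(h/\ell)\ \le\ h\,\mu(1/\ell)+\bigl(\tfrac12-\phi'(\ell)\bigr)(h-1)-G(h).$$
2. *If $|\beta|\le1/6$, then*
$$(1-h)\beta-G(h)\ \le\ \tfrac{12}5h\beta^2.$$

*Proof.* We have
$$G'(h)=\ln\frac{3h}{1+2h},\qquad G''(h)=\frac1{h(1+2h)},\qquad G(1)=G'(1)=0.$$
The two sides of Part (1) have the same value and the same derivative at $h=1$. Put $y=h/\ell\ge h$. By (6.3.1), the second derivative of the left side is
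$$\frac{y^2\mu''(y)-1/2}{h^2}\ \le\ -\frac{y}{h^2(1+2y)}\ \le\ -G''(h).$$
This proves Part (1).

For Part (2), put $s=\beta+\frac{12}5\beta^2$, so that $|s|\le\frac75|\beta|\le\frac7{30}$. We must show that $G(h)+hs\ge\beta$. Since $e^{-s}<3/2$, the convex function $G(h)+hs$ attains its minimum where $3h/(1+2h)=e^{-s}$. The minimum equals $\frac12\ln(3-2e^{-s})$. So it suffices to check that $e^{2\beta}+2e^{-s}\le3$.

We use $e^w\le1+w+\frac35w^2$ for $|w|\le1/3$, together with $s^2\le2\beta^2$:
$$e^{2\beta}+2e^{-s}\ \le\ 3+2\beta+\tfrac{12}5\beta^2-2s+\tfrac65s^2\ =\ 3-\tfrac{12}5\beta^2+\tfrac65s^2\ \le\ 3.\qquad∎$$

The next lemma is the main step.

**(6.5) Lemma.** *There is a vector $g\in{\mathbb R}^n$ such that*
$$\Phi(x)\le D+\langle g,\,x-\mathbf 1\rangle\quad\text{for all positive }x\in K,$$
*where $D$ is defined by (2.5.1).*

*Proof.* We introduce the following objects, none of which depends on $x$:
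$$\gamma_j=\phi'(\ell_j),\qquad C=\sum_{j=1}^n\gamma_j\,u_j\otimes u_j,\qquad y_j=\gamma_ju_j-Cu_j.$$
By Lemma 6.3 and (3.1.1), the numbers $\gamma_j$ and the eigenvalues of $C$ lie in $[0,1/6]$.

Fix $x$ and an orthonormal eigenbasis of $H=H(x)$. For a vector $w$ of this basis, with eigenvalue $h=h_w$, put
$$\alpha_j=\frac{\xi_j\langle u_j,w\rangle^2}{h},\qquad\Phi_w=\sum_{j=1}^n\alpha_j\Bigl(\frac12\ln h+\mu(h/\ell_j)\Bigr).$$
The $\alpha_j$ are non-negative and sum to 1.

The number $q_j$ is the average of the numbers $\ell_j/h_w$ with weights $\langle u_j,w\rangle^2/\ell_j$. Since $\phi$ is convex,
$$\phi(q_j)\le\sum_w\frac{\langle u_j,w\rangle^2}{\ell_j}\,\phi\Bigl(\frac{\ell_j}{h_w}\Bigr)=\sum_w\frac{\langle u_j,w\rangle^2}{h_w}\,\mu\Bigl(\frac{h_w}{\ell_j}\Bigr).$$
It follows that
$$\Phi(x)\le\sum_w\Phi_w. \tag{6.5.1}$$

Now fix $w$ and let $\beta=\sum_j\alpha_j\gamma_j-\langle Cw,w\rangle$. Then $|\beta|\le1/6$. The two parts of Lemma 6.4 give, in turn,
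$$\begin{aligned}\Phi_w&\le h\sum_j\alpha_j\mu(1/\ell_j)+\Bigl(\frac12-\langle Cw,w\rangle\Bigr)(h-1)+(1-h)\beta-G(h)\\&\le\sum_j\xi_j\langle u_j,w\rangle^2\mu(1/\ell_j)+\Bigl(\frac12-\langle Cw,w\rangle\Bigr)(h-1)+\frac{12}5h\beta^2.\end{aligned} \tag{6.5.2}$$
Because $Hw=hw$, we have
$$h\langle Cw,w\rangle=\langle Cw,Hw\rangle=\sum_j\xi_j\langle u_j,w\rangle\langle Cu_j,w\rangle.$$
Therefore $h\beta=\sum_j\xi_j\langle u_j,w\rangle\langle y_j,w\rangle$. Since $\sum_j\xi_j\langle u_j,w\rangle^2=h$, the Cauchy–Schwarz inequality yields
$$h\beta^2\le\sum_j\xi_j\langle y_j,w\rangle^2.$$
We substitute this into (6.5.2) and sum over $w$. By (6.5.1),
$$\Phi(x)\le\sum_j\xi_j\phi(\ell_j)+\operatorname{tr}\Bigl(\bigl(\tfrac12I-C\bigr)\bigl(H(x)-I\bigr)\Bigr)+\frac{12}5\sum_j\xi_j\|y_j\|^2.$$

The right side is an affine function of $x$, so it remains to show that its value at $\mathbf 1$ is at most $D$. The trace term vanishes there, since $H(\mathbf 1)=I$. By (3.1.1) and Lemma 6.3,
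$$\sum_j\|y_j\|^2=\sum_j\gamma_j^2\ell_j-\operatorname{tr}C^2=\frac12\sum_{i,j}p_{ij}^2(\gamma_i-\gamma_j)^2\le\frac1{72}\sum_{i,j}p_{ij}^2(\ell_i-\ell_j)^2.$$
As $\frac{12}5\cdot\frac1{72}=\frac1{30}$, the lemma follows. ∎

**(6.6) Proof of Theorem 2.5.** Theorem 3.2 and Lemmas 6.2 and 6.5 give, for every $r\in{\mathbb R}^n$,
$$1\le(2\pi)^{d/2}e^{D-n}\int_Ke^{\langle g-\mathbf 1-r,\ x-\mathbf 1\rangle}\,dx.$$
Choose $r=g-\mathbf 1$. The integral becomes $\operatorname{vol}K$, and (3.1.2) gives $R(z)\ge e^{-D}$. ∎

## 7. Proofs of Theorems 2.2 and 2.6

**(7.1) Proof of the lower bounds in Theorem 2.2.** Suppose that a number $\ell_*$ satisfies either $\ell_*\le\min_j\ell_j$ or $\ell_*\ge\max_j\ell_j$. Then
$$(\ell_i-\ell_j)^2\le(\ell_i-\ell_*)^2+(\ell_j-\ell_*)^2.$$
We use this for $i\ne j$. Since $\sum_{i:\,i\ne j}p_{ij}^2=\ell_j(1-\ell_j)$, we obtain
$$D\le\sum_{j=1}^n\Bigl(\phi(\ell_j)+\frac1{15}\ell_j(1-\ell_j)(\ell_j-\ell_*)^2\Bigr). \tag{7.1.1}$$
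Also, the bound $\phi''\ge2/15$ implies that for $0\le s_0<s_1\le1$ and $s\in[s_0,s_1]$,
$$\phi(s)\le\frac{(s_1-s)\phi(s_0)+(s-s_0)\phi(s_1)}{s_1-s_0}-\frac1{15}(s-s_0)(s_1-s). \tag{7.1.2}$$

For Part (1), take $\ell_*=0$. Since $\phi(s)\le s^2/12$ and $s(1-s)\le1/4$, we get $D\le(\frac1{12}+\frac1{60})\sigma=\sigma/10$.

For Part (2), take $\ell_*=\delta$ and $[s_0,s_1]=[0,\delta]$. By (7.1.2), the $j$-th term of (7.1.1) is at most $\ell_j\mu(1/\delta)$. Hence $D\le d\mu(1/\delta)\le d\delta/12$.

Part (3) is the case $\delta=1$. In each case we conclude by Theorem 2.5. ∎

**(7.2) Proof of the upper bounds in Theorem 2.2.** Here the method is Ball's [Ba89]. It was applied to the simplex by Webb [We96] and to the Fourier integral below by Barvinok and Rudelson [BR21]. The first upper bound of Part (2) is implicit in [BR21].

Let $f(s)=e^{-s}$ for $s\ge0$ and $f(s)=0$ for $s<0$. At the analytic center, the vector $(1/\zeta_j)$ is orthogonal to $\ker A$. Hence $\sum_j\xi_j=n$ on $K$, and (3.1.2) becomes
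$$R=(2\pi)^{d/2}\int_{Ux=U\mathbf 1}\prod_jf(\xi_j)\,dx. \tag{7.2.1}$$

For Part (3), write $x=\mathbf 1+Vy$ and apply Lemma 6.1 to the non-zero rows of $V$. Their squared lengths are $c_j=1-\ell_j$. A zero row contributes the factor $e^{-1}$, and a non-zero row contributes $c_j^{c_j/2}\le1$. So the integral in (7.2.1) is at most 1.

For Parts (1) and (2), let each $f_j$ be either $f$ or its majorant $e^{-|s|}$. Correspondingly, $|\hat f_j(s)|$ is $(1+s^2)^{-1/2}$ or $2(1+s^2)^{-1}$. The function
$$y\longmapsto\int_{Ux=y}\prod_jf_j(\xi_j)\,dx$$
is integrable, and log-concave by Prékopa's theorem. It is positive near $U\mathbf 1$, hence continuous there. Fourier inversion gives
$$R\le(2\pi)^{-d/2}\int_{{\mathbb R}^d}\prod_j\bigl|\hat f_j(\langle u_j,t\rangle)\bigr|\,dt.$$
We apply Lemma 6.1 and the formula $\int_{\mathbb R}(1+s^2)^{-y}\,ds=\sqrt{\pi/y}\,e^{\chi(y)}$ for $y>1/2$. The result is $\ln R\le\sum_jT_j$, where
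$$T_j=\begin{cases}\ell_j\,\chi\bigl(1/(2\ell_j)\bigr)&\text{if }f_j=f\text{ and }\ell_j<1,\\[2pt](1-\ell_j/2)\ln2+\ell_j\,\chi(1/\ell_j)&\text{if }f_j(s)=e^{-|s|}.\end{cases}$$

We need Watson's inequality [Wa59],
$$\chi(y)\le-\frac12\ln\Bigl(1-\frac3{4y}\Bigr)\quad\text{for }y>3/4. \tag{7.2.2}$$
To verify it, let $\psi(y)=(y-\frac34)\,\Gamma(y-\frac12)^2/\Gamma(y)^2$. Then $\psi(y+1)/\psi(y)=1+1/\bigl(16y^2(y-\frac34)\bigr)>1$, and $\psi(y)\to1$ as $y\to\infty$. So $\psi(y)<1$, which is (7.2.2).

For Part (2), take all $f_j=f$. The quantity
$$\sqrt{2\pi}\,e^{\chi(1/(2\ell))}=\int_{\mathbb R}(1+\ell s^2)^{-1/(2\ell)}\,ds$$
increases with $\ell$, because the integrand does. Hence $\ln R\le d\chi(1/(2\delta))$, and (7.2.2) gives the second bound.

For Part (1), take $f_j=f$ exactly when $\ell_j\le3/5$. Write $\ell=\ell_j$. We use (7.2.2) and the convexity of $-\ln(1-s)$ in three ranges.

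- If $\ell\le3/5$, then $T_j\le-\frac\ell2\ln(1-\frac32\ell)\le\frac56(\ln10)\,\ell^2<2\ell^2$.
- If $3/5<\ell\le2/3$, then $T_j\le(1-\frac\ell2)\ln2-\frac\ell2\ln(1-\frac34\ell)\le\ln2<2\ell^2$.
- If $\ell>2/3$, the same two summands are at most $\frac32\ell^2\ln2$ and $\ell^2\ln2$, so again $T_j<2\ell^2$.

Summing over $j$ gives $\ln R\le2\sigma$. ∎

**(7.3) Proof of Corollary 2.3.** The eigenvalues of $BB^T$ are at least $2\lambda$, so $\ell_j\le\theta^2/(2\lambda)\le\epsilon/(2d)$. By Part (2) of Theorem 2.2,
$$1-\epsilon\le e^{-\epsilon/24}\le R\le\Bigl(1-\frac{3\epsilon}{4d}\Bigr)^{-d/2}\le\Bigl(1-\frac{3\epsilon}4\Bigr)^{-1/2}\le1+\epsilon.\qquad∎$$

**(7.4) Proof of Theorem 2.6.** By the definition of $\mu$, inequality (2.6.1) is equivalent to
$$\operatorname{vol}P\ge{\mathcal E}(z)\exp\{-\mu(k+1)-(d-1)\mu(1)\}. \tag{7.4.1}$$
It suffices to prove this at a point where $\mathcal E$ is largest. Such a point is the volumetric center of Vaidya [Va96].

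We first check that the maximum is attained. Let $w_1,\dots,w_n$ be the rows of a matrix whose columns are an orthonormal basis of $\ker A$. The factor $T$ in (3.1.2) equals $\det\bigl(\sum_j\zeta_j^{-2}w_j\otimes w_j\bigr)^{-1/2}$. Since $P$ is bounded, the eigenvalues of this matrix are bounded away from 0. The largest one tends to infinity if $\zeta_j\to0$ for some $j$ with $w_j\ne0$. The coordinates with $w_j=0$ are constant on $P$. So $\mathcal E$ tends to 0 at the relative boundary of $P$ and has a maximum at a positive point $z$.

We have $\partial\ln{\mathcal E}/\partial\zeta_j=c_j/\zeta_j$, where $c_j=1-\ell_j$. At the maximum this gradient lies in the row space of $A$. Hence $c=(c_1,\dots,c_n)$ lies in the row space of $B$, that is, $c=U^Tt$ with $\|t\|=\|c\|$. Choose $j$ with $c_j$ largest. Since $\sum_ic_i=k$,
$$c_j^2=\langle u_j,t\rangle^2\le\ell_j\|c\|^2\le(1-c_j)\,k\,c_j.$$
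Thus $c_j\le k/(k+1)$, and all the scores lie in $[\ell_*,1]$, where $\ell_*=1/(k+1)$.

Now apply (7.1.1), and (7.1.2) on the interval $[\ell_*,1]$. We have $\sum_j(1-\ell_j)/(1-\ell_*)=k+1$ and $n-k-1=d-1$. Therefore
$$D\le\mu(k+1)+(d-1)\mu(1)-\frac1{15}\sum_{j=1}^n(1-\ell_j)(\ell_j-\ell_*)\bigl(1-\ell_j(\ell_j-\ell_*)\bigr).$$
The last sum is non-negative, so (7.4.1) follows from Theorem 2.5.

Suppose that equality holds in (2.6.1) at some positive point. Then it holds at the maximum point as well, and the last sum vanishes. So every $\ell_j$ is either $\ell_*$ or 1, and exactly $n-k-1$ of them equal 1. A score $\ell_j$ equals 1 precisely when the $j$-th coordinate is constant on $P$. Hence $n-k-1$ coordinates are constant on $P$.

For a central section of the regular simplex, take $z=\mathbf 1/n$. Then $B=A/n$, and (2.6.1) is the stated bound. In the case of equality, $n-k-1$ coordinates are identically $1/n$ on the section, so the section is parallel to a $k$-dimensional face. Conversely, such a section is a copy of the face scaled by $(k+1)/n$, and it has the stated volume. ∎

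## 8. Proof of Theorem 2.8

We use two further inequalities of Brascamp and Lieb, Theorems 4.1 and 5.1 of [BL76b].

**(8.1) Lemma.** *Let $M$ be a positive definite matrix, and let $\Omega\subset{\mathbb R}^d$ be a convex body symmetric about 0. Let $L$ be a smooth even function on $\Omega$ such that $L(t)-\frac12\langle Mt,t\rangle$ is convex. Then for the probability measure on $\Omega$ with density proportional to $e^{-L}$,*
$$\operatorname{var}f\le{\mathbf E}\langle M^{-1}\nabla f,\nabla f\rangle\qquad\text{and}\qquad{\mathbf E}\langle a,t\rangle^4\le3\langle M^{-1}a,a\rangle^2$$
*for all smooth $f$ and all $a\in{\mathbb R}^d$.*

**(8.2) Proof of Theorem 2.8.** Let $Q=BB^T$. Then $\ell_j/v_j=\langle Q^{-1}a_j,a_j\rangle\le\|a_j\|^2/(2\lambda)$. Since $\sum_j\ell_j=d$, we get $\tilde\sigma\le\theta^2d/(2\lambda)$.

Let $x_j$ be a random variable with mean $\zeta_j$, geometric in the integer case and Bernoulli in the binary case. Its variance is $v_j$. Put $\varphi_j(s)={\mathbf E}\,e^{is(x_j-\zeta_j)}$. By Theorems 3.1 and 3.3 and Lemmas 7.1 and 8.1 of [BH10],
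$${\mathcal N}=\frac{e^S}{(2\pi)^d}\int_{[-\pi,\pi]^d}F(t)\,dt,\qquad F(t)=\prod_{j=1}^n\varphi_j(\langle a_j,t\rangle). \tag{8.2.1}$$
Let $\Omega=\{t:\ \|t\|_\infty\le1/(4\theta)\}$ and $I_0=\int_{{\mathbb R}^d}e^{-q}=(2\pi)^{d/2}(\det Q)^{-1/2}$. The formula of the theorem holds with
$$\kappa=\frac1{I_0}\int_\Omega F,\qquad\Delta=\frac1{(2\pi)^d}\int_{[-\pi,\pi]^d\setminus\Omega}F.$$

*The factors on $\Omega$.* For $t\in\Omega$, the number $s=\langle a_j,t\rangle$ satisfies $\omega_j|s|\le1/4$. In this range write $\ln\varphi_j=-\alpha_j+i\beta_j$, where $\alpha_j$ is even, $\beta_j$ is odd, and both vanish at 0 together with their first derivatives. Direct differentiation gives
$$(\ln\varphi_j)''(s)=-v_j(c+iy)^{-2},\qquad c=\cos\frac s2,\quad y=\eta_j\sin\frac s2.$$
Here $\eta_j=-(2\zeta_j+1)$ in the integer case and $\eta_j=2\zeta_j-1$ in the binary case. We have $|y|\le\omega_j|s|$ and $c^2\ge1-s^2/4\ge63/64$. Hence
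$$1-4\omega_j^2s^2\le1-\frac{3y^2}{c^2}\le\operatorname{Re}\,(c+iy)^{-2}\le\frac1{c^2}\le1+s^2$$
and
$$\bigl|\operatorname{Im}\,(c+iy)^{-2}\bigr|\le\frac{2|y|}{c^3}\le3\omega_j|s|.$$
These bounds, and their integrals from 0, give
$$\alpha_j''\ge\tfrac34v_j,\qquad\bigl|\alpha_j(s)-\tfrac12v_js^2\bigr|\le\tfrac13v_j\omega_j^2s^4,\qquad|\beta_j'(s)|\le\tfrac32v_j\omega_js^2.$$

Thus $F=e^{-L+if}$ on $\Omega$, where $L(t)=\sum_j\alpha_j(\langle a_j,t\rangle)$ is even, $f(t)=\sum_j\beta_j(\langle a_j,t\rangle)$ is odd, and $L-\frac34q$ is convex. Put
$$W(t)=\sum_{j=1}^nv_j\omega_j^2\langle a_j,t\rangle^4.$$
The matrix $Q^{-1/2}B$ has operator norm 1, so
$$|L-q|\le\frac W3,\qquad\langle Q^{-1}\nabla f,\nabla f\rangle\le\sum_j\frac{\beta_j'(\langle a_j,t\rangle)^2}{v_j}\le\frac94W. \tag{8.2.2}$$

*The phase.* Let $I_1=\int_\Omega e^{-L}$, and let $\mathbf E$ now refer to the density $e^{-L}/I_1$ on $\Omega$. Then $\kappa=(I_1/I_0)\,{\mathbf E}\cos f$. Lemma 8.1 with $M=\frac34Q$, together with (8.2.2), gives
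$${\mathbf E}\,W\le\tfrac{16}3\tilde\sigma,\qquad{\mathbf E}f^2=\operatorname{var}f\le3\,{\mathbf E}\,W\le16\tilde\sigma.$$
Hence $1-8\tilde\sigma\le{\mathbf E}\cos f\le1$.

*The modulus.* By (8.2.2),
$$I_0\ge\int_\Omega e^{-L}\Bigl(1-\frac W3\Bigr)\ge(1-2\tilde\sigma)I_1.$$
Under the Gaussian density $e^{-q}/I_0$, the mean of $W$ is $3\tilde\sigma$, and each coordinate of $t$ has variance at most $1/(2\lambda)$. So the complement of $\Omega$ has Gaussian measure at most $\tau=d\,e^{-\lambda/(16\theta^2)}$, and
$$I_1\ge\int_\Omega e^{-q}\Bigl(1-\frac W3\Bigr)\ge(1-\tau-\tilde\sigma)I_0.$$
For $\tilde\sigma\le1/9$, these estimates give $1-9\tilde\sigma-\tau\le\kappa\le1+3\tilde\sigma$. If $\lambda\ge16\theta^2d/\epsilon$, then $\tilde\sigma\le\epsilon/32$ and $\tau\le de^{-d/\epsilon}\le\epsilon/e$. This proves Part (1).

*The outer region.* We repeat the argument of Lemma 7.2 of [BH10]. Let $t\in[-\pi,\pi]^d\setminus\Omega$, and choose a coordinate $t_i$ with $|t_i|>1/(4\theta)$. Let $x\in[-\pi,\pi]^n$ be congruent to $A^Tt$ modulo $2\pi$. For $y\in Y_i$ we have $\langle y,x\rangle\equiv t_i\pmod{2\pi}$, so $|\langle y,x\rangle|\ge|t_i|$. It follows that $\rho\|x\|^2\ge1/(16\theta^2)$.

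In both the integer and the binary case, for $|s|\le\pi$,
$$|\varphi_j(s)|^2\le\frac1{1+2v_j(1-\cos s)}\le\frac1{1+4\alpha s^2/\pi^2}\le e^{-2\alpha s^2/\pi^2}.$$
Since $|\varphi_j|$ is $2\pi$-periodic, we obtain
$$|F(t)|\le e^{-\alpha\|x\|^2/\pi^2}\le\exp\{-\alpha/(160\,\theta^2\rho)\}.$$
Part (2) follows. ∎
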